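\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theo}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}

\def\eps{\varepsilon}
\def\A{\mathcal{A}}

\title{On the conjecture of Jackson and Thomassen on $k$-connected orientations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Jackson and Thomassen conjectured that every $2k$-connected graph has a
$k$-vertex-connected orientation. We prove that connectivity $(3+o(1))k$ is
sufficient for all graphs. For triangle-free graphs, and more generally when
each edge lies in $o(k)$ triangles, we prove that connectivity $(2+o(1))k$ is
sufficient, which is asymptotically best possible.
\end{abstract}

\section*{Introduction}

To \emph{orient} a graph is to choose a direction for each of its edges, and
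this paper asks how much connectivity can survive the choice. For
edge-connectivity the answer is known exactly: a $k$-arc-connected orientation
exists precisely when the graph is $2k$-edge-connected. This is due to Robbins
\cite{Robbins} for $k=1$ and to Nash-Williams \cite{NW} in general.

For vertex-connectivity, denote by $f(k)$ the least integer such that every
$f(k)$-connected graph has a $k$-connected orientation. Counting the arcs at a
vertex gives $f(k)\geq 2k$. Thomassen \cite{Th89} conjectured that $f(k)$ is
finite and, with Jackson, proposed its value.
\begin{conj}[Jackson and Thomassen \cite{Th89}]\label{JT}
  Every $2k$-connected graph has a $k$-connected orientation.
\end{conj}
Jord\'an \cite{Jordan} proved that $f(2)$ is finite and Thomassen \cite{Th15}
that $f(2)=4$. Finiteness for all $k$ was established by Garamv\"olgyi,
Jord\'an, Kir\'aly and Vill\'anyi \cite{GJKV}, who used rigidity matroids to
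show $f(k)\leq 320k^2$. Bai, Bang-Jensen and Yan \cite{BBY} recently lowered
this to $(8+o(1))k^2$. Graphs with degrees linear in their order were treated
by Bang-Jensen and Wei \cite{BW}.

Call a graph on more than $k$ vertices \emph{weakly $2k$-connected} if it
stays connected whenever $a$ vertices and $b$ edges with $2a+b<2k$ are deleted.
Frank \cite{Frank} conjectured that this necessary condition guarantees a
$k$-connected orientation, which would imply Conjecture \ref{JT}. Durand de
Gevigney \cite{DdG} refuted Frank's conjecture for every $k\geq3$ and showed
that the corresponding decision problem is NP-complete. So an exact
characterization is not to be expected, and the question that remains is how
much connectivity suffices.

We prove that $f(k)\leq(3+o(1))k$. We also prove Conjecture \ref{JT}
asymptotically for triangle-free graphs: here connectivity $(2+o(1))k$
suffices, while $K_{2k-1,2k-1}$ shows that $2k-1$ does not. Both results are
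cases of one statement: if each edge lies in at most $t$ triangles, then
connectivity $2k+\min\{k,t/2\}+o(k)$ suffices. Nothing is assumed about the
order or the maximum degree. Since a weakly $2k$-connected graph is
$k$-connected, it follows that Frank's condition guarantees a
$(\frac13-o(1))k$-connected orientation. We do not settle Conjecture \ref{JT}
itself. The end of the paper explains why our argument stops at $3$ for
general graphs.

The proof orients a small share of the edges so as to create large sets of
vertices that are almost inseparable, which we call anchors. The anchors are
then linked by a forest, and all other edges are oriented at random. If the
result had a small separation, one of its sides would contain a further anchor.

Section \ref{pre} collects notation and known results. In Section \ref{elem}
we prove the statement on element-connectivity that links the anchors. In
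Section \ref{vertex} we state the theorems and construct the orientation. In
Section \ref{find} we show how to find a further anchor.

\section{Preliminaries}\label{pre}

Graphs are finite and simple unless they are called multigraphs. For a graph or
an edge set $J$, we write $N_J(v)$ for the neighbourhood of $v$, $d_J(v)$ for
its degree, $d_J(v,A)$ for the number of its neighbours in $A$, and $e_J(A,A')$
for the number of edges between disjoint sets $A$ and $A'$. An edge
\emph{leaves} $A$ if it has exactly one end in $A$.

In a digraph, an \emph{out-neighbour} of a set $A$ is a vertex outside $A$ that
receives an arc from $A$. A \emph{split} is a partition $(X,S,Y)$ of the vertex
set, with possibly empty parts, such that no arc goes from $X$ to $Y$. Its
\emph{sides} are $X$ and $Y$. A digraph on more than $k$ vertices is
\emph{$k$-connected} if $|S|\geq k$ for every split with nonempty sides. An
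orientation is \emph{Eulerian} if indegree equals outdegree at each vertex.

Let $T$ be a set of \emph{terminals} in a multigraph or a digraph. The
\emph{elements} are the edges or arcs and the non-terminal vertices. The set
$T$ is \emph{$k$-element-connected} if each terminal can reach every other one
after the deletion of any set of fewer than $k$ elements. By Menger's theorem,
this means that each ordered pair of terminals is joined by $k$
element-disjoint paths.

We use the following known results.
\begin{enumerate}[(K1)]
  \item (Mader \cite{MaderCycle}) In a $k$-connected graph, if no edge of a
  cycle can be deleted without destroying $k$-connectivity, then the cycle
  contains a vertex of degree $k$.
  \item (Hind and Oellermann \cite{HO}) If $T$ is $k$-element-connected in a
  multigraph and $e$ joins two non-terminals, then this property survives the
  deletion of $e$ or survives the contraction of $e$.
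  \item (Seymour \cite{Seymour}) Every $2$-edge-connected graph has a
  nowhere-zero $6$-flow. Hence it has an orientation in which each direction
  receives at least a sixth of the edges of every cut.
  \item (Bollob\'as and Thomason \cite{BT}, Koml\'os and Szemer\'edi \cite{KS})
  For some absolute constant $c$, every graph of average degree at least $ct^2$
  contains a subdivision of $K_t$.
\end{enumerate}
We also use the Lov\'asz local lemma and Chernoff's bounds \cite{AS}. A
binomial variable exceeds $2\mu$ with probability at most $e^{-\mu/3}$ if its
mean is at most $\mu$. It is below $\mu/2$ with probability at most
$e^{-\mu/8}$ if its mean is at least $\mu$. A sum of at most $n$ independent
uniform signs exceeds $a$ in absolute value with probability at most
$2e^{-a^2/2n}$.

\begin{prop}\label{removal}
  Let $G$ be a $2k$-connected graph and let $R$ be a set of edges such that
  $G-R$ has minimum degree larger than $2k$. Then there is $R'\subseteq R$ such
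  that $R\setminus R'$ is a forest and $G-R'$ is $2k$-connected.
\end{prop}
\begin{proof}
  Take $R'\subseteq R$ maximal with $G-R'$ $2k$-connected, and apply (K1) to
  $G-R'$.
\end{proof}

\section{Element-connectivity}\label{elem}

We need an orientation result for element-connectivity that also balances the
degrees. Its rooted analogue, without degree conditions, is due to Kir\'aly and
Lau \cite{KL}. As in their work, the main tool is (K2). A related use of (K2),
to split off a vertex of a hypergraph, appears in \cite{CCK}.

\begin{prop}\label{minimal}
  Let $T$ be an independent set of at least two terminals in a multigraph $N$.
  Suppose that $T$ is $2k$-element-connected and that deleting any edge
  destroys this property. Then $N-T$ is a forest, no component of $N-T$ is
  joined to a terminal by two edges, no non-terminal has degree $1$, and some
  terminal has degree $2k$.
\end{prop}
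\begin{proof}
  Every edge has a non-terminal end. So minimality excludes loops, parallel
  edges and non-terminals of degree $1$. If $e$ joins two non-terminals, then
  $T$ is $2k$-element-connected in $N/e$ by (K2). Moreover $N/e$ is again
  minimal, because an edge that can be deleted from $N/e$ can be deleted from
  $N$. Hence we can contract all such edges in turn without ever creating
  parallel edges. This proves the first two assertions.

  In the resulting bipartite graph, let $c(A)$ be the number of non-terminals
  with neighbours in both $A$ and $T\setminus A$. The function $c$ is symmetric
  and submodular, and it is at least $2k$ on nonempty proper subsets of $T$.
  Call $A$ \emph{tight} if $c(A)=2k$. By minimality, for each edge $yu$ with
  $y\in T$ there is a tight set in which $y$ is the only neighbour of $u$.

  Let $A_0$ be a minimal tight set and suppose that $|A_0|\geq2$. Some
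  non-terminal $u$ has two neighbours $y,y'$ in $A_0$, since otherwise
  $c(A_0)\geq 4k$. Take a tight set $A$ containing $y$ but not $y'$. If
  $A\cup A_0\neq T$, then $A\cap A_0$ is tight by submodularity. Otherwise
  $T\setminus A$ is a tight proper subset of $A_0$. Both cases contradict the
  choice of $A_0$. So $A_0$ is a single terminal, of degree $2k$.
\end{proof}

\begin{prop}\label{element}
  Let $N$ be a multigraph with all degrees even and let $N_0$ be a spanning
  subgraph in which $T$ is independent and $2k$-element-connected. Then $N$ has
  an Eulerian orientation such that $T$ is $k$-element-connected in the
  induced orientation of $N_0$.
\end{prop}
\begin{proof}
  We use induction on $|T|$, the case $|T|\leq1$ being clear. We may assume
  that $N_0$ is minimal, so Proposition \ref{minimal} applies. Let $y$ be a
  terminal of degree $2k$ in $N_0$. Call the edges of $N$ outside $N_0$
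  \emph{idle}.

  We modify $N$ as follows. At each non-terminal, move an even number of the
  ends of idle edges to a new vertex, so that at most one remains. Move all
  ends of idle edges at $y$, whose number is even, to another new vertex.
  Finally, replace $y$ by a complete graph on $2k$ new non-terminals, each
  receiving one of the $2k$ remaining edges at $y$. The edges of this complete
  graph are added to $N_0$.

  All degrees are still even. Element-disjoint paths through $y$ can be routed
  through disjoint edges of the complete graph, so $T-y$ is
  $2k$-element-connected in the new $N_0$. By induction we obtain an
  orientation, and it induces an Eulerian orientation of $N$. In the induced
  orientation of $N_0$, the set $T-y$ is $k$-element-connected even when $y$
  is not counted as an element, and $k$ arcs enter $y$ and $k$ arcs leave it.

  A non-terminal that is not isolated in $N_0$ has at least two edges there,
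  and it kept at most one idle edge. Hence it has both an entering and a
  leaving arc in $N_0$. So each arc of $N_0$ leaving $y$ extends, through one
  tree of $N_0-T$, to a dipath ending in $T-y$. These $k$ dipaths use different
  trees and are therefore element-disjoint. In the same way there are $k$
  element-disjoint dipaths from $T-y$ to $y$. Thus $T$ is
  $k$-element-connected.
\end{proof}

\section{Vertex-connectivity}\label{vertex}

Our main result is the following.
\begin{theo}\label{main}
  For every $\eps>0$ there is $k_0$ such that the following holds for all
  $k\geq k_0$ and $t\geq0$. If each edge of a graph lies in at most $t$
  triangles and its connectivity is at least $(2+\eps)k+\min\{k,t/2\}$, then it
  has a $k$-connected orientation.
\end{theo}

We derive it from a statement that separates connectivity from degrees.
\begin{theo}\label{tech}
  For every $\eps\in(0,1]$ there is $k_0$ such that the following holds for all
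  $k\geq k_0$. Let $G=(V,E)$ be a $2k$-connected graph of minimum degree at
  least $(2+\eps)k$. Suppose that its minimum degree is at least $(3+\eps)k$,
  or that $|N_G(u)\cup N_G(v)|\geq(4+\eps)k$ for every edge $uv$. Then $G$ has a
  $\lceil(1-\eps)k\rceil$-connected orientation.
\end{theo}

Let $G$ be as in Theorem \ref{tech}. Fix an integer $m\geq1000/\eps$ and put
\[
  p=1/m,\quad C=2m+10,\quad M=m^{12},\quad \Delta_0=k^2,\quad
  \Delta_{i+1}=\Delta_i^{C+1},\quad \omega=\Delta_M.
\]
From now on $k$ is large in terms of $m$, and implicit constants depend only on
$m$. In particular $\omega=k^{O(1)}$.

An \emph{anchor} is a triple $(B,I,F)$, where $B,I\subseteq V$ and $F$ is a
digraph on $V$ obtained by orienting some edges of $G$, such that
\begin{enumerate}[({A}1)]
  \item $|B|\geq2k$, and $d_G(v,I)\geq k$ for every $v\in B\setminus I$;
  \item every split $(X,S,Y)$ of $F$ with $|S|<k$ has a side containing at most
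  $p|S\cap I|$ vertices of $B$;
  \item a vertex $v$ is incident to at most $2p\,d_G(v)$ arcs of $F$ if
  $v\in I$, and to at most $2p\,d_G(v,I)$ arcs of $F$ otherwise.
\end{enumerate}
We call $I$ the \emph{interior} and the vertices of $B$ the \emph{pins}. Each
anchor is assigned one of three types, subject to the following requirements.
\begin{itemize}
  \item Type 1: $I\subseteq B$.
  \item Type 2: $B\subseteq I$, all arcs of $F$ lie in $I$, and $F[I]$ is
  strongly connected.
  \item Type 3: as for type 2, and in addition the side in (A2) can be chosen
  to contain fewer than $\omega$ vertices of $I$.
\end{itemize}
A family of anchors is \emph{admissible} if no edge is used twice, anchors of
the same type have disjoint interiors, and the edges not used by the family
form a $2k$-connected graph on $V$. The empty family is admissible. Let $\A$ be
an admissible family of maximum cardinality and let $G'$ be the graph of unused
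edges. By (A3) and (A1), every vertex $v$ satisfies
\begin{equation}\label{degG}
  d_{G'}(v)\geq(1-8p)\,d_G(v)
\end{equation}
and is a pin of at most $3+d_G(v)/k$ anchors.

Add to $G'$ one terminal for each anchor, adjacent to its pins. The terminals
are $2k$-element-connected. Let $N_0$ be a minimal spanning subgraph with this
property. By Proposition \ref{minimal}, the edges of $G'$ in $N_0$ form a
forest $H$, which is empty if $|\A|\leq1$. Pair the vertices of odd degree of
$N_0$ by new edges and apply Proposition \ref{element}. This orients $N_0$ so
that the terminals are $k$-element-connected, and so that the indegree and the
outdegree of each $v\in V$ in $H$ differ by at most $4+d_G(v)/k$.

\begin{prop}\label{random}
  The orientation of $H$ extends to an orientation $D'$ of $G'$ with the
  following properties.
  \begin{enumerate}[(i)]
    \item The indegree and the outdegree of each vertex $v$ differ by at most
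    $2k^{-1/3}d_G(v)$.
    \item Let $W$ be a set of at least $\sqrt k$ vertices, each of degree at
    most $\omega$ in $G$, such that $G[W]$ is connected. Let
    $S\subseteq V\setminus W$ with $|S|<k$. Then the numbers of arcs from $W$
    to $S$ and from $S$ to $W$ differ by at most $2k^{0.9}|W|$.
  \end{enumerate}
\end{prop}
\begin{proof}
  The forest $H$ contributes at most half of each bound, since it has at most
  $|W|+k$ edges between $W$ and $S$. Orient the other edges independently and
  uniformly. Let $A_v$ be the event that they contribute more than half of the
  bound in (i). Let $A_W$ be the event that they contribute more than half of
  the bound in (ii) for some $S$. Put $w(A_v)=k^{-2/3}d_G(v)/5$ and
  $w(A_W)=k^{0.7}|W|$. By Chernoff's bound,
  \[
    \Pr(A_v)\leq2e^{-k^{-2/3}d_G(v)/2},\qquad
    \Pr(A_W)\leq2(\omega|W|+1)^k e^{-k^{0.8}|W|/2}.
  \]
  So each event $A$ has probability at most $e^{-2w(A)}$, and it depends on at
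  most $\omega w(A)$ edges.

  Put $x_A=e^{-w(A)}$. A vertex lies in at most $(e\omega)^s$ of the sets $W$
  of size $s$. Hence the sum of $x_A$ over the events depending on a given edge
  is at most $1/(2\omega)$. The product of $1-x_{A'}$ over the events $A'$
  sharing an edge with $A$ is therefore at least $e^{-w(A)}$, and the local
  lemma applies.
\end{proof}

Let $D$ be the orientation of $G$ formed by $D'$ and the arcs of the anchors.
By \eqref{degG} and Proposition \ref{random}, in $D'$
\begin{equation}\label{semi}
  \text{the indegree and outdegree of $v$ are at least }
  \max\{d_G(v)/3,\ (1+\eps/3)k\}.
\end{equation}
The next fact is the core of the argument. It is proved in Section \ref{find}.
\begin{prop}\label{key}
  Every nonempty set of vertices that contains no pin has at least $k$
  out-neighbours and at least $k$ in-neighbours in $D$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tech}]
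  Suppose that $D$ has a split $(X,S,Y)$ with nonempty sides and
  $|S|<(1-\eps)k$. For each anchor take a side given by (A2), move the pins of
  this anchor on that side into $S$, and assign the terminal of the anchor to
  the other side. Each vertex lies in at most three interiors, so at most
  $3p|S|$ vertices are moved. We obtain a split $(X_0,S_0,Y_0)$ with $|S_0|<k$.
  Both of its sides are nonempty by \eqref{semi}, so both contain a pin by
  Proposition \ref{key}.

  A pin outside $S_0$ lies on the same side as the terminals of all anchors
  having it as a pin. Hence both sides have received a terminal, and no arc of
  $N_0$ goes from the first side to the second. This contradicts the
  $k$-element-connectivity of the terminals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  We may assume that $\eps\leq1$. Put $\eps'=\eps/10$ and
  $k'=\lceil k/(1-\eps')\rceil$. The connectivity, and hence the minimum degree
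  $\delta$, is at least $(2+\eps')k'$. If $t\geq2k$, then
  $\delta\geq(3+\eps')k'$. Otherwise the two ends of every edge have at least
  $2\delta-t\geq(4+\eps')k'$ neighbours together. So Theorem \ref{tech} applies
  with $\eps'$ and $k'$.
\end{proof}

\section{Finding anchors}\label{find}

In this section we prove Proposition \ref{key}. All definitions are invariant
under reversing every arc, so it suffices to treat out-neighbours. Suppose that
$X$ is a nonempty set containing no pin whose set $S$ of out-neighbours in $D$
has size less than $k$. Put $Y=V\setminus(X\cup S)$. We shall contradict the
maximality of $\A$, using the following two observations.

First, $X$ meets no interior of type 1. An interior of type 2 or 3 that meets
$X$ also meets $S$, since it is strongly connected and contains a pin. So $X$
meets fewer than $k$ interiors of each of these types. As $Y$ contains more
than $k$ pins of every anchor, $X$ contains at most $k\omega$ vertices of
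interiors of type 3.

Second, call $R\subseteq E(G')$ \emph{light} if $d_R(v)\leq2p\,d_G(v)$ for all
$v$. By \eqref{degG}, Proposition \ref{removal} applies to $G'$ and any light
set $R$. New anchors built from the resulting set $R'$ leave the graph of
unused edges $2k$-connected.

Put $\beta=p^{10}$. For a subgraph $J$ of $G'$ and a set $L$ of its vertices,
consider the following degree conditions.
\begin{enumerate}[(D1)]
  \item $d_J(v)\geq(3+\eps/2)k$ for all $v\in L$.
  \item $d_J(v)\geq(2+\eps/2)k$ for all $v\in L$, and
  $|N_J(u)\cup N_J(v)|\geq(4+\eps/2)k$ for every edge $uv$ of $J[L]$.
  \item $L$ is independent in $J$, and $d_J(v)\geq(1+\eps/4)k$ for all
  $v\in L$.
\end{enumerate}

\begin{prop}\label{gap}
  There exist $\Delta\in\{\Delta_0,\dots,\Delta_{M-1}\}$, disjoint sets
  $L,P\subseteq X$ with $L\neq\emptyset$, and a subgraph $J$ of $G'$, each edge
  of which meets $L$, such that one of {\rm(D1)--(D3)} holds, $d_J(v)\leq\Delta$
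  for all $v\in L$, $|P|\leq|L|/\Delta^C$, and at most $\beta k|L|$ edges of $J$
  leave $L\cup P\cup S$.
\end{prop}
\begin{proof}
  If $G'[X]$ has more than $5k|X|$ edges, let $J_0$ be a minimal subgraph of it
  of minimum degree at least $5k$, and put $A=V(J_0)$. Each edge of $J_0$ has an
  end of degree $5k$, so $J_0$ has at most $5k|A|$ edges. Otherwise put $A=X$
  and let $J_0$ consist of all edges of $G'$ meeting $X$. Then at most $6k|X|$
  arcs of $D'$ have their tail in $X$, so $\sum_{v\in X}d_G(v)\leq18k|X|$ by
  \eqref{semi}.

  Write $n=|A|$. In both cases $\sum_{v\in A}d_{J_0}(v)\leq18kn$, and $J_0$ and
  $A$ satisfy (D1) or (D2), by \eqref{degG} in the second case. Choose
  $\Delta=\Delta_i$ with $i<M$ such that the vertices of $A$ with degree in
  $(\Delta,\Delta^{C+1}]$ have degree sum at most $18kn/M$. Call these vertices
  \emph{medium}. Let $L_0$ and $P$ consist of the vertices of $A$ of smaller and
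  of larger degree, respectively. Then $|A\setminus L_0|\leq18n/k$ and
  $|P|\leq18n/(k\Delta^C)$. So the bound on $|P|$ holds for any choice of $L$
  with $|L|\geq\beta n/20$. In the first case we take $L=L_0$ and let $J$
  consist of the edges of $J_0$ meeting $L$.

  Now consider the second case. Call a vertex of $L_0$ \emph{lonely} if its
  component in $J_0[L_0]$ has fewer than $\sqrt k$ vertices. Suppose that at
  least $\beta n/10$ vertices are lonely. By \eqref{semi}, each of them has at
  least $(1+\eps/3)k-\sqrt k$ out-neighbours in $(A\setminus L_0)\cup S$. At
  most $432n/(\eps M)\leq\beta n/20$ of them have $\eps k/24$ or more medium
  neighbours. Let $L$ consist of the other lonely vertices, and let $J$ consist
  of the edges of $J_0$ between $L$ and $P\cup S$. Then (D3) holds and no edge
  leaves $L\cup P\cup S$.

  Suppose finally that fewer than $\beta n/10$ vertices are lonely. Apply
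  Proposition \ref{random}(ii) to each component of $J_0[L_0]$ with at least
  $\sqrt k$ vertices. We find that, in $D'$, the arcs from $X$ to $S$ outnumber
  those from $S$ to $X$ by at most $2k^{0.9}n+\beta kn/10+18n$. All edges
  between $X$ and $Y$ are directed into $X$. Summing Proposition
  \ref{random}(i) over $X$ therefore gives $e_{G'}(X,Y)\leq\beta kn/5$. So we
  may again take $L=L_0$ and the edges of $J_0$ meeting $L$.
\end{proof}

Fix $\Delta,L,P,J$ as in Proposition \ref{gap} and put
\[
  q=12k\Delta\leq\Delta^2,\qquad r=\Delta^{2m+5},\qquad \tau=p\beta k/4.
\]
We next reduce the problem to a set of size polynomial in $k$. One obstruction
to this is expansion, and the following fact turns expansion into an anchor of
type 3.

\begin{prop}\label{expander}
  Let $G_1$ be a nonempty graph of maximum degree at most $\Delta$ in which
  every nonempty set $W$ of at most $r$ vertices is left by more than
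  $\tau|W|$ edges. Then there are sets $B\subseteq I\subseteq V(G_1)$ with
  $|B|=2k$ and a strongly connected orientation $F$ of $G_1[I]$ such that every
  split $(X',S',Y')$ of $F$ with $|S'|<k$ has a side containing fewer than $q$
  vertices, of which at most $p|S'|$ are in $B$.
\end{prop}
\begin{proof}
  The graph $G_1$ has more than $r$ vertices. Let $I$ be a minimal set of at
  least $q$ vertices that is left by at most $q$ edges. Then $|I|>r$. If
  $\emptyset\neq W\subseteq I$ and $|I\setminus W|\geq q$, then more edges leave
  $I\setminus W$ than $I$. So more than half of the edges leaving $W$ end in
  $I$. Hence, in $G_1[I]$, a nonempty set $W$ is left by more than $\tau|W|/2$
  edges if $|W|\leq r-q$, and by more than $q/2$ edges if both $W$ and
  $I\setminus W$ have at least $q$ vertices.

  In particular $G_1[I]$ is $2$-edge-connected. Let $F$ be an orientation given
  by (K3). For a split with $|S'|<k$, fewer than $k\Delta=q/12$ arcs leave $X'$.
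  So one of its sides has fewer than $q$ vertices.

  We choose vertices $b_1,\dots,b_{2k}$ and pairwise disjoint sets
  $T_i\ni b_i$ of size at most $2q^{m+1}$ with the following property: if
  $b_i\notin S'$ and $|S'\cap T_i|<m$, then in $F-S'$ the vertex $b_i$ reaches
  at least $q$ vertices and is reached from at least $q$ vertices. This proves
  the proposition, since each $b_i$ on the small side then accounts for $m$
  vertices of $S'$.

  Let $U$ be the union of the sets chosen so far, so $|U|\leq\Delta^{2m+3}$. A
  \emph{trap} is a set of fewer than $q$ vertices of $I\setminus U$ with fewer
  than $m$ out-neighbours outside $U$. If $W$ is a union of traps and
  $|W|\leq r-q$, then counting the arcs leaving $W$ gives
  \[
    \tau|W|/12\leq m|W|+\Delta|U|,
  \]
  and hence $|W|\leq\Delta|U|$. By adding traps one at a time, we see that all
  traps together cover at most $\Delta|U|$ vertices. The same holds in the
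  reverse of $F$. Choose $b\in I\setminus U$ outside the traps of both kinds.

  For every set $K$ of fewer than $m$ vertices other than $b$, the vertex $b$
  reaches at least $q$ vertices in $F-U-K$. Fix an out-tree $A(K)$ in this
  digraph with root $b$ and $q$ vertices. Call $\emptyset$ \emph{listed}, and
  call $K+x$ listed whenever $K$ is listed, $|K|<m-1$ and $x\in A(K)-b$. The
  trees of the listed sets cover a set $T^+$ of at most $q^{m+1}$ vertices. If
  $b\notin S'$ and $|S'\cap T^+|<m$, then the tree of a largest listed subset of
  $S'$ avoids $S'$. Define $T^-$ in the same way in the reverse of $F$. We take
  $b$ and $T^+\cup T^-$ as the next vertex and the next set.
\end{proof}

\begin{prop}\label{local}
  There exist a nonempty set $W\subseteq L$ with $|W|\leq k^{O(1)}$ and a set
  $Z\subseteq P$ with $|Z|\leq|W|/k$ such that at most $4\beta k|W|$ edges of
  $J$ join $W$ to vertices outside $W\cup Z\cup S$.
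\end{prop}
\begin{proof}
  Put $n=|L|$. If $n\leq k\omega^2$, take $W=L$ and $Z=P$. So assume that
  $n>k\omega^2$, and let $J_1=J[L\cup P]$.

  A \emph{pattern} consists of three items:
  \begin{itemize}
    \item a partition of $L$ into \emph{parts} of size at most $r$, each
    inducing a connected subgraph of $J_1$;
    \item a digraph $\Gamma$ on $P$ with outdegrees less than $k^5$, in which
    the two ends of each arc are adjacent in $J_1$ to a common part;
    \item for some of the parts, a \emph{label}, which is a vertex of $P$
    adjacent to the part in $J_1$.
  \end{itemize}
  For $h\in P$, let $Z_h$ consist of $h$ and its out-neighbours in $\Gamma$. An
  edge of $J_1$ is \emph{covered} if it lies inside a part, or if it joins a
  part with label $h$ to $Z_h$.

  There are at most $(\Delta+1)^n$ partitions, as each is determined by a rooted
  spanning forest. There are at most $(\Delta+1)^n$ labellings. The digraph
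  $\Gamma$ has at most $k^5|P|\leq n$ arcs, chosen among at most $nr\Delta^2$
  pairs. So there are $e^{O(n\log k)}$ patterns.

  Let $R$ contain each edge of $J_1$ independently with probability $p$. By
  Chernoff's bound, with probability $1-o(1)$ every pattern with at least
  $\beta kn$ uncovered edges has at least $p\beta kn/2$ uncovered edges in $R$.
  The expected number of edges of $R$ at vertices $v$ with
  $d_R(v)>2p\,d_G(v)$ is at most $2\Delta ne^{-2pk/3}=o(n)$. Fix an outcome
  with the first property and with at most $n$ such edges. Delete these edges to
  obtain a light set, and apply Proposition \ref{removal}. The resulting set
  $R'$ satisfies $|R\setminus R'|\leq3n$.

  We construct a pattern with few uncovered edges in $R'$. The vertices of $L$
  in interiors of type 3 become singleton parts. They meet at most
  $k\omega\Delta\leq n$ edges. From the rest of $L$, repeatedly remove a minimal
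  nonempty set $W$ with $|W|\leq r$ that is joined to the other remaining
  vertices by at most $\tau|W|$ edges of $R'$, and make it a part. By
  minimality it is connected in $R'$. If some vertices remain when no such set
  exists, then Proposition \ref{expander} applies to the edges of $R'$ between
  them. It gives an anchor of type 3 that can be added to $\A$, a
  contradiction. So we obtain a partition of $L$ with at most $\tau n+n$ edges
  of $R'$ between different parts.

  Choose a simple graph $\Gamma$ on $P$, with as many edges as possible, whose
  edges can be assigned to distinct parts so that both ends of each edge are
  adjacent in $R'$ to its part. Suppose that $\Gamma$ has a subgraph of minimum
  degree at least $k^5$. By (K4) it contains a subdivision of $K_{k(2k+1)}$.
  Routing the edges through their parts, we find $k$ vertex-disjoint
  subdivisions of $K_{2k+1}$ in $R'$, all inside $X$. Orient each of them as a
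  subdivision of the tournament on $\mathbb Z_{2k+1}$ with arcs from $i$ to
  $i+1,\dots,i+k$. This tournament is $k$-connected, so we obtain $k$ anchors of
  type 2 whose pins are the branch vertices. They can replace the fewer than $k$
  anchors of type 2 whose interiors meet $X$, a contradiction.

  Hence $P$ can be ordered so that each vertex has fewer than $k^5$ later
  neighbours in $\Gamma$. Direct the edges of $\Gamma$ forwards. The parts
  assigned to edges meet at most $k^5|P|r\Delta\leq n$ edges of $J_1$. For any
  other part, its $R'$-neighbours in $P$ form a clique of $\Gamma$, by
  maximality. If this clique is nonempty, label the part by its first vertex.
  The resulting pattern has at most $\tau n+5n<p\beta kn/2$ uncovered edges in
  $R$. So it has fewer than $\beta kn$ uncovered edges in $J_1$.

  Take each unlabelled part as a set $W$, with $Z=\emptyset$. For each $h\in P$,
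  group the parts with label $h$ into sets $W$ with $k^7\leq|W|<k^7+r$, leaving
  out fewer than $k^7$ vertices, and take $Z=Z_h$. These sets $W$ are disjoint
  and cover at least $3n/4$ vertices. The numbers of edges of $J$ from $W$ to
  vertices outside $W\cup Z\cup S$ sum to at most $2\beta kn+\beta kn$. So one
  of the pairs $(W,Z)$ is as required.
\end{proof}

It remains to find an anchor of type 1 near $W$. We do so by choosing a
smallest set with small boundary, an idea that goes back to Mader
\cite{MaderSub} and was used for inseparable sets in \cite{CDHH}. The concave
correction term is in the spirit of the expanders of Koml\'os and Szemer\'edi
\cite{KS}.

\begin{proof}[Proof of Proposition \ref{key}]
  Take $W$ and $Z$ from Proposition \ref{local}. Put $V_0=W\cup Z\cup S$ and
  $N=|V_0|$. An edge of $J$ from $W$ to a vertex outside $V_0$ is called
  \emph{outer}. Let $E_0$ be the set of the other edges of $J$ meeting $W$. Some
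  vertex of $W$ has at most $4\beta k$ outer edges. By the degree conditions,
  $N>k$ and $|W|\geq\eps k/5$. So $N=O(|W|)$ and $N\leq k^{O(1)}$.

  Let $R$ contain each edge of $E_0$ independently with probability $p$. By
  Chernoff's bounds and a union bound, we can fix an outcome with the following
  properties.
  \begin{enumerate}[(a)]
    \item $R$ is light.
    \item Every vertex of $W$ with at most $p^4k$ outer edges has at least
    $100p^2k$ $R$-neighbours in $W\cup Z$.
    \item Let $A,A'\subseteq V_0$ be disjoint sets of size at most $3k$. Let
    $E_1$ be the set of edges of $E_0$ from $A$ to $A'$, or the set of those
    from $A$ to $V_0\setminus(A\cup A')$. If $|E_1|\geq k^{3/2}$, then
    $|R\cap E_1|\geq p|E_1|/2$.
  \end{enumerate}
  For (b), note that such a vertex has at least $\eps k/5\geq200pk$
  $J$-neighbours in $W\cup Z$. For (c), there are only $N^{O(k)}$ sets $E_1$.

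  Obtain $R'$ from $R$ by Proposition \ref{removal}. Below, $d$ and $e$ without
  a subscript refer to $R'$. Let $W'$ be the set of vertices of $W$ with at most
  $p^4k$ outer edges and at most $\sqrt k$ edges in the forest $R\setminus R'$.
  Then $|W\setminus W'|\leq4p^6|W|+2N/\sqrt k\leq5p^6|W|$.

  Put $j=1$ if (D3) holds and $j=2$ otherwise. Put $\lambda=k^{0.9}$,
  $\theta=p^{11}k$ and
  \[
    g(x)=(1-p)\min\Big\{1,\frac x\lambda\Big\}+p\min\Big\{1,\frac x{2k}\Big\},
    \qquad
    \varphi(x)=p^4x\Big(2-\frac{\log x}{\log N}\Big).
  \]
  On $[1,N]$ we have $\varphi(x)\geq p^4x$ and $0\leq\varphi'(x)\leq2p^4$. For
  $Q\subseteq W'$ and $U\subseteq V_0\setminus Q$, define
  \[
    \psi(Q,U)=\sum_{z\in V_0\setminus(Q\cup U)}g(d(z,Q))+\frac{e(Q,U)}{p^4k},
  \]
  and let $\partial Q$ be the set of $z\in V_0\setminus(Q\cup U)$ with
  $d(z,Q)\geq\lambda$. Call $(Q,U)$ \emph{feasible} if $|Q|\geq\theta$,
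  $d(v,U)\leq2p^4k$ for all $v\in Q$, and
  \[
    \psi(Q,U)\leq(j+2p^4)k+\varphi(|Q|).
  \]
  The pair $(W',\emptyset)$ is feasible, because
  $\psi(W',\emptyset)\leq N-|W'|\leq k+p^4|W'|$. Fix a feasible pair $(Q,U)$
  with $|Q|$ minimum.

  \medskip\noindent\emph{Step 1: the case $|Q|\leq2k$.}
  Call $z\in\partial Q$ \emph{strong} if $d_J(z,Q)\geq(1+p)k$. We show that if
  $|Q|\leq2k$, then $|Q|>k$ and at least $(2+p)k-|Q|$ vertices are strong.

  We have $\psi(Q,U)\leq(j+6p^4)k$, so $|\partial Q|\leq(j+3p)k$. The number of
  edges of $R$ from $Q$ to vertices outside $Q\cup\partial Q$ is at most
  \[
    (2p^4k+\sqrt k)|Q|+\lambda\psi(Q,U)/(1-p)\leq3p^4k|Q|.
  \]
  By (c) and the bound on outer edges, $J$ has at most $7p^3k|Q|\leq p^2k|Q|$
  edges from $Q$ to vertices outside $Q\cup\partial Q$. So all but at most
  $p|Q|$ vertices of $Q$ have at most $pk$ such edges. Call these vertices
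  \emph{typical}.

  Under (D3), a typical vertex has degree at most $(1+4p)k$ in $J$, which is
  impossible. Under (D2), a typical vertex has at least $\eps k/3>p|Q|$
  $J$-neighbours in $Q$, so one of them is typical. This gives
  $(4+\eps/2)k\leq|Q|+|\partial Q|+2pk$, contradicting $|Q|\leq2k$. Hence (D1)
  holds, and a typical vertex shows that $x=|Q|/k\geq1+\eps/3$. If at most
  $(2+p-x)k$ vertices were strong, then counting $e_J(Q,\partial Q)/k^2$ in two
  ways would give
  \[
    x(3+\eps/2-p^2-x)\leq(2+p-x)x+(x+2p)(1+p)\leq x(3+5p-x),
  \]
  which is false. In particular, $|Q|>k$ in all cases.

  \medskip\noindent\emph{Step 2: the interior.}
  Let $I$ consist of $Q$ and the vertices $z\in\partial Q\setminus S$ with
  $d(z,Q)>2k$. Then $I\subseteq X$. We claim that
  \begin{equation}\label{inner}
    d(v,I)\geq p^8k\quad\text{for all }v\in I.
  \end{equation}
  This is clear outside $Q$. Every $v\in Q$ satisfies $d(v,U)\leq2p^4k-1$.
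  Indeed, otherwise removing $v$ from $Q$ would decrease $\psi$ by at least
  $1-1/(p^4k)\geq2p^4$ and give a smaller feasible pair.

  Suppose that $v\in Q$ violates \eqref{inner}. By (b), it has at least $90p^2k$
  $R'$-neighbours $z\notin Q\cup U$ with $d(z,Q)\leq2k$. Move $v$ from $Q$ to
  $U$. The term of each such $z$ in $\psi$ decreases by at least $p/(2k)$, and
  the last term of $\psi$ increases by at most $p^4$. So $\psi$ decreases by at
  least $45p^3-p^4\geq2p^4$. The new pair is feasible, a contradiction.

  \medskip\noindent\emph{Step 3: $Q$ is hard to separate.}
  Let $S'\subseteq V_0$ with $|S'|<k$, and let $Q_1,Q_2$ partition
  $Q\setminus S'$, where $\theta\leq|Q_1|\leq|Q_2|$. Put
  \[
    \ell=e(Q_1,Q_2)+\sum_{z\in\partial Q\setminus S'}\min\{d(z,Q_1),d(z,Q_2)\}.
  \]
  We claim that $\ell\geq k^{0.8}|Q_1|$. The function $g$ is nondecreasing,
  linear on $[0,\lambda]$ and at most $\min\{1,x/\lambda\}$. Comparing terms
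  vertex by vertex gives
  \[
    \psi(Q_1,U)+\psi(Q_2,U)\leq\psi(Q,U)+j|S'|+2\ell/\lambda.
  \]
  Here a vertex of $S'\setminus Q$ adds at most $1$. A vertex of $S'\cap Q$ adds
  at most $2$, and it adds nothing when $j=1$, because $Q$ is then independent.
  Neither $(Q_1,U)$ nor $(Q_2,U)$ is feasible, and
  $\varphi(|Q|)\leq\varphi(|Q_1|+|Q_2|)+2p^4k$. Hence
  \[
    2\ell/\lambda>\varphi(|Q_1|)+\varphi(|Q_2|)-\varphi(|Q_1|+|Q_2|)
    \geq p^4|Q_1|\frac{\log2}{\log N},
  \]
  and the claim follows.

  \medskip\noindent\emph{Step 4: the anchor.}
  If $|Q|>2k$, put $B=I$. Otherwise $I=Q$, and we let $B$ consist of $Q$ and the
  strong vertices $z$ with $d(z,Q)\geq p^8k$. Let $Q'\subseteq Q$ with
  $|Q\setminus Q'|\leq k+\theta$. We have
  \begin{equation}\label{extra}
    e(A,Q')\geq p^2k|A|/3
  \end{equation}
  for every set $A$ of $\lceil\theta\rceil$ vertices of $I\setminus Q$, directly
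  from the definition of $I$. When $|Q|\leq2k$, the same inequality holds for
  every set $A$ of $\lceil\theta\rceil$ strong vertices. Indeed, in that case
  $e_J(A,Q')\geq(pk-\theta)|A|$, property (c) applies, and the forest
  $R\setminus R'$ has at most $3k$ edges between $A$ and $Q'$. Taking $Q'=Q$
  shows that fewer than $\theta$ strong vertices are left out of $B$. So (A1)
  holds by Step 1, and every vertex of $B$ satisfies the inequality in
  \eqref{inner}.

  Consider the edges of $R'$ with one end in $Q$ and the other in
  $Q\cup\partial Q$. Keep each of them with probability $p$ and orient it
  uniformly, all independently, to obtain $F$. With probability $1-o(1)$ the
  following statements hold.
  \begin{enumerate}[(i)]
    \item Each $z\in\partial Q$ meets at most $2p\,d(z,Q)$ arcs of $F$, and each
    vertex of $B$ has at least $p^9k/4$ out-neighbours and at least $p^9k/4$
    in-neighbours in $I$.
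    \item For all $S',Q_1,Q_2$ as in Step 3, the digraph $F-S'$ has dipaths from
    $Q_1$ to $Q_2$ and from $Q_2$ to $Q_1$.
    \item For every set $A$ of $\lceil\theta\rceil$ vertices of $B\setminus Q$
    and every $Q'$ as above, $F$ has arcs in both directions between $A$ and
    $Q'$.
  \end{enumerate}
  Statement (i) follows from Chernoff's bounds. For (ii), Step 3 provides
  $k^{0.8}|Q_1|$ edge-disjoint paths of length at most two, each of which becomes
  a dipath in a given direction with probability at least $p^2/4$. For each
  value of $|Q_1|$ there are only $N^{O(|Q_1|)}$ choices of $S'$ and $Q_1$, as
  $|Q_1|\geq p^{11}k$. For (iii), there are $N^{O(k)}$ choices, and each fails
  with probability $e^{-\Omega(k^2)}$ by \eqref{extra}. Fix such an $F$. Then
  (A3) follows from (a) and (i).

  To check (A2), let $(X',S',Y')$ be a split of $F$ with $|S'|<k$. By (ii), one
  side contains fewer than $\theta$ vertices of $Q$. Say this side is $X'$, the
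  other case being symmetric. By (iii) with $Q'=Q\cap Y'$, it contains fewer
  than $\theta$ vertices of $B\setminus Q$. So $|B\cap X'|<2\theta$. If
  $B\cap X'$ contains a vertex, then the out-neighbours of this vertex in
  $I\subseteq B$ lie in $X'\cup S'$. By (i),
  \[
    |S'\cap I|\geq p^9k/4-2\theta\geq2\theta/p.
  \]
  Hence $|B\cap X'|\leq p|S'\cap I|$ in all cases.

  So $(B,I,F)$ is an anchor of type 1. Its edges belong to $R'$, and its
  interior lies in $X$, which meets no interior of type 1. It can therefore be
  added to $\A$, contradicting the maximality of $\A$.
\end{proof}

The constant $3$ is used only in Step 1, where an anchor needs $2k$ pins.
Consider a long sequence of cliques of order $c<k$ in which consecutive cliques
are completely joined. Away from the ends its vertices have degree $3c-1$, yet a
set that no clique of the sequence separates has at most $2c$ vertices. Reaching
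the constant $2$ for all graphs by this method would therefore require a version
of Proposition \ref{element} in which each pin can carry both an entering and a
leaving path.

\end{document}
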